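\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\an}{\mathsf{a}}
\newcommand{\ta}{\tilde{\mathsf{a}}}
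\newcommand{\pp}{\mathsf{p}}
\newcommand{\Nb}{\mathsf{N}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Radiative Transport Limit of the Dirac Equation in a Radiation Field:\\
the Klein--Nishina Law}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper derives the Boltzmann equation of Compton scattering from the Dirac
equation coupled, with small charge $\lambda$, to a Maxwell field with an
ultraviolet cutoff. The field is either a classical Gaussian field or a quantized
field in a quasi-free state, and Planck's law is allowed without infrared cutoff.
The usual kinetic time $\lambda^{-2}$ carries no scattering. On the time scale
$\lambda^{-4}$ we obtain, for all macroscopic times and uniformly in the initial
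state, a spin-resolved transport equation with the Klein--Nishina and
Breit--Wheeler cross sections. We also prove self-averaging for Fermi gases in
classical radiation, and thermalization and diffusion of an electron in black-body
radiation beyond the kinetic time.

The main tool is a perturbed test function expansion in Wick polynomials of the
field. No Markov property is assumed. It is replaced by Huygens' principle and the
finite propagation speed of the Dirac equation, which together show that the
electron cannot disturb the radiation it is going to meet.
\end{abstract}

\section{Introduction}

An electron in a gas of photons is expected to follow a linear Boltzmann equation
whose collisions are Compton scatterings. Pauli \cite{Pauli} used such an equation
to study the equilibrium between electrons and black-body radiation, and Klein and
Nishina \cite{KN} computed its cross section from the Dirac equation. Formal
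derivations are available, see e.g.\ \cite{NP}, but we know of no rigorous one. In
this paper we give one, starting from the Dirac equation in a classical or
quantized radiation field.

The question belongs to the theory of waves in weakly random media, in which the
phase space energy density is described by radiative transport equations
\cite{RPK}. For a medium of strength $\lambda$ these hold at times of order
$\lambda^{-2}$. For static media they were justified by diagrammatic expansions in
\cite{Spohn,EY,LS}; see \cite{ESY,BDH} for diffusion at longer times. For media
that decorrelate in time there are martingale and PDE proofs \cite{BPR,PV}. The
Dirac system was treated by Gu and Bal \cite{GB}, whose paper is our starting
point. They take the electromagnetic potential to be a Markov process with a
spectral gap. They prove that the cross modes vanish and that the propagating modes
converge to the deterministic solution of a transport system.

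The Markov assumption excludes the fields that solve Maxwell's equations in vacuum.
For these fields the picture is different. Their power spectrum lies on the light
cone, whereas the scattering kernel of \cite{GB} evaluates the spectrum at
differences of points of the mass shell, which lie off the cone. In other words, a
free electron can neither absorb nor emit one photon. Scattering needs two photons
and takes a time of order $\lambda^{-4}$. The dynamics must be controlled over this
much longer time, although the correlations of the field decay only like $t^{-1}$
along light rays.

The closest results for quantized fields concern processes involving one boson.
Erd\H{o}s \cite{Erdos} derived the Boltzmann equation at time $\lambda^{-2}$ for a
nonrelativistic electron and phonons with a smooth dispersion law and bounded
occupation numbers. De Roeck and Fr\"ohlich \cite{DF} and De Roeck and Kupiainen
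\cite{DK} proved diffusion for all times for a lattice particle of mass
$\lambda^{-2}$, in which an internal degree of freedom makes one-boson processes
possible. At zero temperature, the scattering theory of the Compton effect is
studied in \cite{FGS}.

Our proof keeps the perturbed test functions of \cite{GB} and replaces the Markov
property by causality. The radiation is a superposition of plane fronts. A front
that has passed the electron cannot be caught again, because the velocity matrices
of the Dirac equation have norm one. Hence the fronts still to come are in their
initial state. We combine this with a crude a priori bound to show that a Wick
polynomial of degree $n$ in the field near the electron has expectation
$O(\lambda^{n-\delta})$, for every $\delta>0$ and well beyond the kinetic time. This
closes the expansion at fourth order, and no sum over Feynman graphs is needed.
Several ingredients are borrowed. The representation by fronts is that of Lax and
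Phillips \cite{LP}, in the thermal form of Jak\v{s}i\'c and Pillet \cite{JP}.
Huygens' principle was used for massless bosons by Buchholz \cite{Bu}. Propagation
estimates for an electron slower than light are central in \cite{FGS}, and the fast
decay of thermal correlations inside the light cone is used in \cite{DF}.

The paper is arranged as follows. Section \ref{sec:main} contains the setting and
the main theorems. Section \ref{sec:outline} constructs the test functions and
reduces the weak form of the transport equation to two propositions. These and the
main theorems are proved in Section \ref{sec:proof}. Thermalization and diffusion
are the subject of Section \ref{sec:long}, and Section \ref{sec:concl} discusses
the scope of the results.

\section{Main results}\label{sec:main}

We use units in which $\hbar$, the speed of light and the electron mass equal one.
The equation is
\begin{equation}\label{eq:dirac}
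i\partial_t\psi=\big(H(\pp)+\lambda\,\alpha\cdot A(t,x)\big)\psi,\qquad
H(p)=\alpha\cdot p+\gamma^0,\qquad \pp=-i\nabla_x,
\end{equation}
and the particle space is $\cH=L^2(\R^3;\CC^4)$. Here $\alpha_j=s_1\otimes s_j$ and
$\gamma^0=s_3\otimes I$, where $s_1,s_2,s_3$ are the Pauli matrices. Throughout,
\[
\eps=\lambda^4,\qquad 0<\lambda\le 1,
\]
and the macroscopic time and position are $\tau=\eps t$ and $y=\eps x$. We write
$\la p\ra=(1+|p|^2)^{1/2}$, and $\les$ denotes an inequality up to a constant
independent of $\lambda$ and of the initial state.

\subsection{Wigner transform and observables}

The eigenvalues of $H(p)$ are $\sigma E(p)$, where $E(p)=\la p\ra$ and
$\sigma=\pm$. The eigenprojections $\Pi_\sigma=\frac12(1+\sigma H/E)$ have rank
two, and
\begin{equation}\label{eq:vel}
\Pi_\sigma\alpha\Pi_\sigma=\sigma v\Pi_\sigma,\qquad v(p)=p/E(p),\qquad
1-|v|\ge \frac1{2E^2}.
\end{equation}
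For a matrix-valued function $a$ of $p$, or of $(y,p)$, let
$\cP a=\sum_\sigma\Pi_\sigma a\Pi_\sigma$. We call $a$ \emph{diagonal} if
$\cP a=a$, and a \emph{cross mode} if $\cP a=0$.

We test the Wigner transform through the anti-Wick quantization, which makes sense
for continuous symbols. Fix $\phi$ with $\|\phi\|_{L^2}=1$ and
$\hat\phi\in C_c^\infty(\R^3)$, let
$\phi_{y,p}(x)=\eps^{3/4}e^{ip\cdot x}\phi(\sqrt\eps(x-y/\eps))$, and set
\[
\Op(a)=(2\pi\eps)^{-3}\int |\phi_{y,p}\ra\la\phi_{y,p}|\otimes a(y,p)\,dy\,dp .
\]
The following facts are standard \cite{Fo}. The map $\Op$ preserves positivity,
$\Op(1)=1$, $\|\Op(a)\|\le\|a\|_\infty$, and
$\Tr\Op(a)=(2\pi\eps)^{-3}\int\tr a$. If
$a(y,p)=\int e^{i\zeta\cdot y}\hat a(\zeta,p)\,d\zeta$ is a Schwartz function, then
\begin{equation}\label{eq:quant}
\Big\|\Op(a)-\int e^{i\eps\zeta\cdot x}\hat a(\zeta,\pp)\,d\zeta\Big\|\to0
\qquad(\eps\to0),
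\end{equation}
and the same is true for the Weyl quantization of $a(\eps x,p)$. Thus
$\la\psi,\Op(a)\psi\ra$ is, up to $o(1)$, the pairing of $a$ with the rescaled
matrix-valued Wigner transform of $\psi$.

\subsection{The radiation field}

A \emph{mode} is a triple $\kappa=(\omega,\theta,j)\in\R\times S^2\times\{1,2\}$.
Its frequency $\omega$ has either sign, its wave vector is $k=\omega\theta$, and
its polarization is $e_\kappa=e_j(\theta)$, where $e_1(\theta),e_2(\theta)$ is a
measurable real orthonormal basis of $\theta^\perp$. We write
$\bar\kappa=(-\omega,\theta,j)$, $\alpha_\kappa=\alpha\cdot e_\kappa$ and
$\int d\kappa=\sum_j\int d\omega\,d\theta$. The field is centered and quasi-free,
with two-point function
\begin{equation}\label{eq:cov}
\E\{A(t,x)\otimes A(0,0)\}=\int\rho(\kappa)\,e_\kappa\otimes e_\kappa\,
e^{-i\omega(t-\theta\cdot x)}\,d\kappa .
\end{equation}
It solves $\Box A=0$ and $\operatorname{div}A=0$, which are Maxwell's equations in
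the Coulomb gauge.

\medskip\noindent\textbf{Assumption.} \emph{We have $\rho=g^2$, where $g$ is real
and measurable, and is smooth in $\omega$ with each $\omega$-derivative bounded
uniformly in $\kappa$. For some $\omega_0<\infty$, $g=0$ when
$|\omega|\ge\omega_0$.}
\medskip

There are two main examples.
\begin{itemize}
\item \emph{Classical radiation:} $\rho(\bar\kappa)=\rho(\kappa)$. Then $A$ is a
smooth real stationary Gaussian random field, and $\E$ is the expectation.
\item \emph{Quantized radiation} with occupation numbers $n$ and a real even form
factor $\varphi\in C_c^\infty(\R)$. Then
$16\pi^3\rho=\varphi(\omega)^2|\omega|(n+1_{\omega>0})$, where $n$ is evaluated at
$(|\omega|\theta,j)$. Planck's law at inverse temperature $\beta\in(0,\infty)$ gives
\begin{equation}\label{eq:planck}
\rho(\omega)=\frac{\varphi(\omega)^2}{16\pi^3}\,\frac{\omega}{1-e^{-\beta\omega}},
\end{equation}
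which satisfies the assumption with no condition on $\varphi(0)$.
\end{itemize}

We treat both at once in the bosonic Fock space $\cF$ over $L^2(d\kappa)$, with
vacuum $\Omega$, annihilation operators $\an$ and number operator $\Nb$. For a
function $h$ of $\kappa$, let $h_{t,x}=e^{i\omega(t-\theta\cdot x)}h$. Put
\[
A(t,x)=\an^*(f_{t,x})+\an(f_{t,x}),\qquad f(\kappa)=g(\kappa)e_\kappa .
\]
Then \eqref{eq:cov} holds with $\E=\la\Omega,\cdot\,\Omega\ra$. In the classical
case this is the Wiener chaos representation. In the quantum case it is the
Araki--Woods representation as written in \cite{JP}, and \eqref{eq:dirac} is the
Dirac--Maxwell model \cite{Arai} in the interaction picture of the field. In
particular it includes the action of the electron on the photons.

For a unit vector $\psi_0\in\cH$, let $\psi_t\in\cH\otimes\cF$ solve
\eqref{eq:dirac} with initial value $\psi_0\otimes\Omega$. The operator
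$V(t)=\alpha\cdot A(t,x)$ and its derivatives change $\Nb$ by one and are bounded
relative to $(\Nb+1)^{1/2}$. So the Dyson series converges for all $t$ in the graph
norm of every power of $\Nb$. It shows that supports in $x$ spread with speed at
most one. For $\psi_0\in H^1$ it converges in $H^1$, which justifies the
differentiations below; the estimates extend to all $\psi_0$ by density. From
$\partial_t\la\psi_t,(\Nb+1)^m\psi_t\ra\les\la\psi_t,(\Nb+1)^{m-1/2}\psi_t\ra$ we get
\begin{equation}\label{eq:N}
\|\psi_t\|=1,\qquad \la\psi_t,\Nb^m\psi_t\ra\le C_m(1+t)^{2m}.
\end{equation}
The averaged evolution of a bounded operator $O$ on $\cH$ is defined by
\[
\la\psi_0,\Phi_t(O)\psi_0\ra=\la\psi_t,(O\otimes1)\psi_t\ra .
\]
In the classical case $\Phi_t(O)=\E\{U(t)^*OU(t)\}$, where $U(t)=U(t,0)$ and
$U(t,s)$ is the random unitary propagator on $\cH$.

\subsection{Main theorems}

Given $p$, two signs $\sigma,\sigma'$ and two modes $\kappa,\kappa'$, set
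\[
p'=p-k-k',\qquad E=E(p),\quad E'=E(p'),\qquad
\Delta_{\sigma\sigma'}=\omega+\omega'+\sigma'E'-\sigma E .
\]
A positive frequency describes an emitted photon, and a negative one an absorbed
photon. For $\omega\omega'\ne0$ the two-photon amplitude is the matrix
\begin{equation}\label{eq:T}
T=\Pi_{\sigma'}(p')\Big[\alpha_{\kappa'}\frac1{\sigma E-\omega-H(p-k)}\alpha_\kappa
+\alpha_\kappa\frac1{\sigma E-\omega'-H(p-k')}\alpha_{\kappa'}\Big]\Pi_\sigma(p);
\end{equation}
the inverses exist by \eqref{eq:div} below. For diagonal $a$, define the scattering
operator and the transport generator by
\begin{align}
\cQ a(p)&=\pi\sum_{\sigma,\sigma'}\iint\rho(\kappa)\rho(\kappa')\,
\delta(\Delta_{\sigma\sigma'})\big(T^*a(p')T-T^*T\,a(p)\big)\,d\kappa\,d\kappa',
\label{eq:Q}\\
\cA a&=\sum_\sigma\sigma\Pi_\sigma\,v\cdot\nabla_ya+\cQ a .\notag
\end{align}
Let $\mathcal X$ be the space of diagonal continuous functions of $(y,p)$ that
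vanish at infinity. We shall see that $\cQ$ is bounded on $\mathcal X$, so that
$\cA$ generates a strongly continuous semigroup there.

\begin{theorem}\label{thm:main}
Let $\tau_0<\infty$. For every $a\in\mathcal X$,
\begin{equation}\label{eq:main}
\lim_{\lambda\to0}\ \sup_{0\le\tau\le\tau_0}
\big\|\Phi_{\tau/\lambda^4}(\Op(a))-\Op(e^{\tau\cA}a)\big\|=0
\end{equation}
in operator norm. For every continuous cross mode $a$ that vanishes at infinity,
\begin{equation}\label{eq:cross}
\lim_{\lambda\to0}\ \sup_{0\le\tau\le\tau_0}
\Big\|\int_0^\tau\Phi_{s/\lambda^4}(\Op(a))\,ds\Big\|=0 .
\end{equation}
\end{theorem}

In particular, take any family of pure or mixed initial states with Wigner measure
$\mu_0$. The diagonal part of the averaged Wigner transform at time
$\tau/\lambda^4$ then converges to $(e^{\tau\cA})^*\cP\mu_0$.

For classical radiation and a gas of particles, the average over the field can be
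removed. The operator $\Gamma$ below is the one-particle density matrix. The bound
on its norm is Pauli's principle, and its trace may be infinite.

\begin{theorem}\label{thm:self}
Suppose that the radiation is classical and that $\rho=0$ at $\omega=0$. Let
$\tau\ge0$, let $a\in\mathcal X$ have compact support, and put
$\Gamma_t=U(t)\Gamma U(t)^*$. Then, uniformly over deterministic operators $\Gamma$
with $\|\Gamma\|\le1$,
\[
\lim_{\lambda\to0}\E\,\Big|\eps^3\Tr\big(\Op(a)\Gamma_{\tau/\eps}\big)
-\eps^3\Tr\big(\Op(e^{\tau\cA}a)\Gamma\big)\Big|^2=0 .
\]
\end{theorem}

\begin{remark}
The condition at $\omega=0$ says that the spatial power spectrum of $A$ is bounded.
The data used in \cite{GB}, with Wigner transform bounded in $L^2$, correspond to
$\eps^3\|\Gamma\|_{\rm HS}^2\les1$. They are covered too: such a $\Gamma$ is the
sum of an operator of norm at most $K$ and one of trace norm $\les\eps^{-3}/K$, for
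any $K$.
\end{remark}

\subsection{Comments on the limiting equation}\label{sec:comments}

\paragraph{Spin.} Let $J$ be complex conjugation followed by $s_3\otimes is_2$. It
is antiunitary, $J^2=-1$, and it commutes with $\alpha$ and $\gamma^0$. We use
Kramers' argument in the following form:
\begin{equation}\label{eq:kramers}
\text{if $Z$ acts on $\operatorname{ran}\Pi_\sigma(p)$ and $JZ^*J^{-1}=Z$, then $Z$
is a scalar.}
\end{equation}
Indeed, $\la Ju,Zu\ra=\la JZu,u\ra=-\la Ju,Zu\ra$. So $Zu$, like $u$, is orthogonal
to $Ju$. In dimension two this makes every $u$ an eigenvector.

Since $T$ commutes with $J$, we get $T^*T=|T|^2\Pi_\sigma(p)$ and
$TT^*=|T|^2\Pi_{\sigma'}(p')$ for a number $|T|^2$. A collision therefore rotates
the spin by a unitary matrix, at a rate that does not depend on the spin. In
particular $e^{\tau\cA}$ preserves positivity.

\paragraph{Reversal.} The map
$(\sigma,\sigma',p,\kappa,\kappa')\mapsto(\sigma',\sigma,p',\bar\kappa,\bar\kappa')$
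preserves $dp\,d\kappa\,d\kappa'$, changes the sign of $\Delta_{\sigma\sigma'}$,
and sends $T$ to $T^*$ when $\Delta_{\sigma\sigma'}=0$. Hence the densities
$w_\sigma$ of the two bands solve the closed system
\begin{equation}\label{eq:boltz}
(\partial_\tau+\sigma v\cdot\nabla_y)w_\sigma(p)
=\pi\sum_{\sigma'}\iint\delta(\Delta_{\sigma\sigma'})|T|^2
\big[\rho(\bar\kappa)\rho(\bar\kappa')w_{\sigma'}(p')
-\rho(\kappa)\rho(\kappa')w_\sigma(p)\big]d\kappa\,d\kappa'.
\end{equation}
If $\sigma=\sigma'$, the two frequencies have opposite signs. For quantized
radiation $\rho(\kappa)\rho(\kappa')$ then contains the Bose factor $n(1+n')$ of
Compton scattering.

\paragraph{Cross sections.} Put
\[
\ell=\sigma E-\theta\cdot p,\quad \ell'=\sigma E-\theta'\cdot p,\quad
r=-\frac{\omega'\ell'}{\omega\ell},\quad h=\frac{1-\theta\cdot\theta'}{\ell\ell'} .
\]
The number $h$ is Lorentz invariant, and evaluating it in the rest frame gives
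$0\le h\le2$. The matrix \eqref{eq:T} is the tree amplitude of quantum
electrodynamics between spinors of unit length. The classical trace computation
\cite[Section 5.5]{PS} says that, when $\Delta_{\sigma\sigma'}=0$,
\begin{equation}\label{eq:KN}
\sum_{j,j'}|T|^2=\frac{|X|}{EE'},\qquad X=r+\frac1r-h(2-h).
\end{equation}
The case $\sigma=-$ reduces to $\sigma=+$ by conjugation with
$\gamma^5=s_1\otimes I$. For $\sigma=\sigma'$ we have $r>0$ and $X\ge1$, and
\eqref{eq:KN} is the Klein--Nishina formula. For $\sigma\ne\sigma'$ we have $r<0$,
and it is the Dirac--Breit--Wheeler formula for the annihilation or creation of a
pair \cite{BW}.

\begin{lemma}\label{lem:rate}
The total rate
$\nu_\sigma(p)=\pi\sum_{\sigma'}\iint\rho(\kappa)\rho(\kappa')
\delta(\Delta_{\sigma\sigma'})|T|^2d\kappa\,d\kappa'$ is $O(1/E)$. In particular
$\|\cQ a\|_\infty\les\|a\|_\infty$.
\end{lemma}

\begin{proof}
Let $F=\frac12\Delta_{\sigma+}\Delta_{\sigma-}
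=\omega\omega'(1-\theta\cdot\theta')-\omega\ell-\omega'\ell'$. Then
$\sum_{\sigma'}\delta(\Delta_{\sigma\sigma'})=E'\delta(F)$. Bound $\rho$ by a
multiple of $1_{|\omega|\le\omega_0}$ and use \eqref{eq:KN}. Exchanging the two
modes inverts $r$, so it suffices to integrate over $|r|\le1$, where
$|X|\le3/|r|$. The function $F$ is affine in $\omega'$, and
$\partial_{\omega'}F=-\ell'/r$ on $F=0$. Thus
$\nu_\sigma\les E^{-1}\int d\theta'/|\ell'|
=4\pi E^{-1}|p|^{-1}\operatorname{arsinh}|p|\le4\pi/E$.
\end{proof}

\paragraph{Pair creation.} Theorem \ref{thm:self} applies to the Dirac sea
$\Gamma=\Pi_-(\pp)$. Its occupation numbers converge to the deterministic solution
of \eqref{eq:boltz} with $w_+=0$ and $w_-=1$ at $\tau=0$. The interband term of the
equation for $w_+$ contains $w_-(p')-w_+(p)$, which is one minus the occupation
numbers of the positron and of the electron. So classical radiation creates pairs
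at the Breit--Wheeler rate, with Pauli blocking.

\section{Outline of the proof}\label{sec:outline}

We enlarge the class of observables to Wick polynomials in the field, on which the
Heisenberg equation is an explicit hierarchy. Given a diagonal $a$, we add
correctors so that the time derivative of the resulting observable is $\eps\cA a$
plus terms with small time integrals.

\subsection{Wick observables}

We regard a mode as the point $(\omega,\theta,e_\kappa)$ of
$\Sigma=[-\omega_0,\omega_0]\times S^2\times S^2$. Let $\cS_n$ be the space of
smooth matrix-valued functions $b(p;\kappa_1,\dots,\kappa_n)$ on
$\R^3\times\Sigma^n$ such that
\[
|b|_m=\max_{|\gamma|\le m}\sup\,\la p\ra^m|\partial^\gamma b|<\infty
\qquad\text{for all }m .
\]
Write $q=k_1+\dots+k_n$. With
$\varphi_\kappa=g(\kappa)\an^*(\kappa)+g(\bar\kappa)\an(\bar\kappa)$ we have
\[
V(t)=\int e^{i\omega t-ik\cdot x}\alpha_\kappa\varphi_\kappa\,d\kappa,\qquad
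\E\{\varphi_{\kappa'}\varphi_\kappa\}=\rho(\kappa)\delta(\kappa'-\bar\kappa).
\]
Fix $\xi=\eps\zeta\in\R^3$. For $b\in\cS_n$ define
\[
W_t(b)=\int e^{i(\xi-q)\cdot x}\,b(\pp;\kappa_1,\dots,\kappa_n)\,
e^{it\sum\omega_i}:\!\varphi_{\kappa_1}\cdots\varphi_{\kappa_n}\!:d\kappa_1\cdots
d\kappa_n,\qquad M_t(b)=\la\psi_t,W_t(b)\psi_t\ra,
\]
where the colons denote normal ordering. For $n=0$ this is
$W_t(b)=e^{i\xi\cdot x}b(\pp)$. For $n\ge1$ we have $M_0(b)=0$.

Wick's rule and the identity $b(\pp)e^{-ik\cdot x}=e^{-ik\cdot x}b(\pp-k)$ give
\begin{equation}\label{eq:heis}
\frac d{dt}M_t(b)=M_t(\cL b),\qquad
\cL=\Lambda+i\alpha\cdot\xi+\lambda(\cC+\cD).
\end{equation}
Here $\alpha\cdot\xi$ acts by left multiplication, and
\begin{align*}
\Lambda b&=i\Big(\sum_i\omega_i\,b+H(p-q)b-bH(p)\Big)\in\cS_n,\\
\cC b&=i\big(\alpha_{\kappa_{n+1}}b(p)-b(p-k_{n+1})\alpha_{\kappa_{n+1}}\big)
\in\cS_{n+1},\\
\cD b&=i\sum_{l=1}^n\int\big(\rho(\kappa_l)\alpha_{\kappa_l}b(p)
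-\rho(\bar\kappa_l)b(p+k_l)\alpha_{\kappa_l}\big)d\kappa_l\in\cS_{n-1},
\end{align*}
with $\cD=0$ on $\cS_0$. The operators $\cC$ and $\cD$ are the uncontracted and the
contracted part of $i[V(t),\cdot\,]$. They are bounded in each norm $|\cdot|_m$ and
enlarge supports in $p$ by at most $\omega_0$. The free flow preserves supports and
is given by
\begin{equation}\label{eq:free}
e^{s\Lambda}b=\sum_{\sigma,\sigma'}e^{is\Delta_{\sigma\sigma'}}
\Pi_{\sigma'}(p-q)\,b\,\Pi_\sigma(p),\qquad
\Delta_{\sigma\sigma'}=\sum_i\omega_i+\sigma'E(p-q)-\sigma E(p).
\end{equation}
Hence $|e^{s\Lambda}b|_m\les\la s\ra^m|b|_m$. On $\cS_0$ the kernel of $\Lambda$
consists of the diagonal symbols, and $\Lambda$ has a continuous inverse on the
cross modes.

\begin{lemma}\label{lem:R}
For all $n,m,N$ there is $m'$ such that
$|\cD e^{s\Lambda}b|_m\les\la s\ra^{-N}|b|_{m'}$ on $\cS_n$. Hence
\[
\cR=\int_0^\infty\cD e^{s\Lambda}\,ds
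\]
is a continuous map from $\cS_n$ to $\cS_{n-1}$.
\end{lemma}

\begin{proof}
Insert \eqref{eq:free} in the definition of $\cD$. In the two terms of index $l$,
the derivative of the phase in $\omega_l$ is
$1-\sigma'\theta_l\cdot v(p-q)$ and $1-\sigma\theta_l\cdot v(p+k_l)$ respectively.
Both are $\gtrsim\la p\ra^{-2}$ by \eqref{eq:vel}. The amplitude is smooth and
compactly supported in $\omega_l$. Taking $m$ derivatives in the other variables
costs $\la s\ra^m$, and each integration by parts in $\omega_l$ gains
$\la p\ra^4/|s|$.
\end{proof}

The next proposition is the analytic core of the paper. Fix a time
$t_*\le\lambda^{-5}$. For $B\subset\R^3$, let $B_R$ be its $R$-neighborhood and put
\[
\mm(B)=\sup_{0\le t\le t_*}\|1_B(\pp)\psi_t\|^2\le1 .
\]
The factor $\mm$ is needed only for Theorem \ref{thm:self}.

\begin{proposition}\label{prop:wick}
Given $n\ge0$, $\delta\in(0,1)$ and $N$, there are $m$ and $R$ with the following
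property. If $|\xi|\le\lambda^2$, $t\le t_*$, and $b\in\cS_n$ vanishes for
$p\notin B$, then
\begin{equation}\label{eq:size}
|M_t(b)|\les\big(\lambda^{n-\delta}\mm(B_R)+\lambda^N\big)|b|_m .
\end{equation}
If $n\ge1$, then also
\begin{equation}\label{eq:aver}
\Big|\int_0^tM_s(b-\lambda\cR b)\,ds\Big|
\les(1+\lambda^2t)\big(\lambda^{n-\delta}\mm(B_R)+\lambda^N\big)|b|_m .
\end{equation}
\end{proposition}

\subsection{Construction of $a_1$ and $a_2$}

Let $a\in\cS_0$ be diagonal. The first corrector must solve $\Lambda a_1=-\cC a$,
so we set
\[
a_1=i\sum_{\sigma,\sigma'}
\frac{\Pi_{\sigma'}(p-k)\,(\cC a)\,\Pi_\sigma(p)}{\Delta_{\sigma\sigma'}} .
\]
For one mode we have
\begin{equation}\label{eq:div}
\Delta_{\sigma\sigma'}\Delta_{\sigma,-\sigma'}=-2\omega\ell,\qquad
|\ell|=|\sigma E-\theta\cdot p|\ge\frac1{2E}.
\end{equation}
This is the absence of one-photon processes. It gives
$1/\Delta_{\sigma\sigma'}=-\Delta_{\sigma,-\sigma'}/(2\omega\ell)$, and the
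singularity at $\omega=0$ is removable. Indeed, if $\sigma'\ne\sigma$, then
$\Delta_{\sigma,-\sigma'}$ vanishes at $\omega=0$. If $\sigma'=\sigma$, the
numerator at $\omega=0$ is $i\Pi_\sigma[\alpha_\kappa,a]\Pi_\sigma$, which vanishes
by \eqref{eq:vel}. Thus $a\mapsto a_1$ is continuous with values in $\cS_1$. Note
that $a_1$ does not depend on $\rho$.

\begin{proposition}\label{prop:ident}
For diagonal $a\in\cS_0$ we have $\cP\cD a_1=0$. With
$a_2=-\Lambda^{-1}\cD a_1\in\cS_0$,
\begin{equation}\label{eq:ident}
\cP\big(\cR^2\cC a_1+\cR\cC a_2\big)=\cQ a .
\end{equation}
In particular, $\cQ$ is continuous on the diagonal symbols in $\cS_0$.
\end{proposition}

\subsection{Construction of $a_4$ and the weak formulation}

Let $\cA_\zeta a=\cP(i\alpha\cdot\zeta\,a)+\cQ a$. By \eqref{eq:vel}, this is the
Fourier transform of $\cA$ in $y$. Define
\[
a_4=-\Lambda^{-1}(1-\cP)\big(i\alpha\cdot\zeta\,a+\cR^2\cC a_1+\cR\cC a_2\big)
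\in\cS_0,\qquad a_\lambda=a+\lambda a_1+\lambda^2a_2+\eps a_4 .
\]
We have $\Lambda a=0$, $\Lambda a_1+\cC a=0$ and $\Lambda a_2+\cD a_1=0$. With
\eqref{eq:ident}, this gives the exact identity
\begin{equation}\label{eq:exact}
\begin{aligned}
\cL a_\lambda=\eps\cA_\zeta a
&+\lambda^2(1-\lambda\cR)\cC a_1+\lambda^3(1-\lambda\cR)(\cR\cC a_1+\cC a_2)\\
&+\eps\lambda\,\cC a_4+i\eps\,\alpha\cdot\zeta\,(a_\lambda-a).
\end{aligned}
\end{equation}

\begin{proposition}\label{prop:weak}
For $\delta\in(0,1)$ there is $m$ such that, for all diagonal $a\in\cS_0$, all
$\zeta\in\R^3$ and all $\tau\le\lambda^{-1}$,
\begin{equation}\label{eq:weak}
\Big|M_{\tau/\eps}(a)-M_0(a)-\int_0^\tau M_{s/\eps}(\cA_\zeta a)\,ds\Big|
\les\lambda^{2-\delta}(1+\tau)\la\zeta\ra^2|a|_m .
\end{equation}
Suppose moreover that $a$ is scalar, $\zeta=0$ and $\tau\le\eps t_*$, and let
$B=\operatorname{supp}\nabla a$. Then $\lambda^{2-\delta}$ may be replaced by
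$\lambda^{2-\delta}\mm(B_R)+\lambda^N$ for any $N$, with $m$ and $R$ depending on
$\delta$ and $N$.
\end{proposition}

\begin{proof}
If $|\zeta|>\lambda^{-2}$, the trivial bound $C(1+\tau)\la\zeta\ra|a|_0$ suffices.
Otherwise integrate \eqref{eq:heis} with $b=a_\lambda$ up to $t=\tau/\eps$, and use
\eqref{eq:exact}. We omit the factor $\la\zeta\ra^2|a|_m$. By \eqref{eq:size},
$M_s(a_\lambda-a)=O(\lambda^{2-\delta})$ at all times, and the second line of
\eqref{eq:exact} contributes $O(\eps t\lambda^{2-\delta})$. The two terms containing
$1-\lambda\cR$ are estimated by \eqref{eq:aver}, with $n=2$ and $n=1$. Each
contributes $O((1+\lambda^2t)\lambda^{4-\delta})=O((1+\tau)\lambda^{2-\delta})$.

If $a$ is scalar, $\cC a$ is supported in $B_{\omega_0}$. If also $\zeta=0$, all
the correctors and error terms are then supported in a fixed neighborhood of $B$.
This gives the last claim.
\end{proof}

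\section{Proof of the main theorems}\label{sec:proof}

We first prove Propositions \ref{prop:wick} and \ref{prop:ident}. We then treat the
cross modes and the expectation, which gives Theorem \ref{thm:main}, and finally
the second moment, which gives Theorem \ref{thm:self}.

\subsection{Causality and the size of Wick observables}

Let $\ta(\kappa)=e^{-i\omega(t-\theta\cdot x)}\an(\kappa)$ be the annihilation
operator seen from the electron. For $I\subset\{1,\dots,n\}$ put
$q_I=\sum_{i\in I}k_i$. Expanding the normal product gives
\begin{equation}\label{eq:normal}
\begin{gathered}
M_t(b)=\sum_I\int\Big\la\prod_{i\in I}\ta(\kappa_i)\psi_t,\
e^{i\xi\cdot x}b_I(\pp;\kappa)\prod_{i\notin I}\ta(\bar\kappa_i)\psi_t\Big\ra
d\kappa_1\cdots d\kappa_n,\\
b_I(p;\kappa)=b(p+q_{I^c};\kappa)\prod_{i\in I}g(\kappa_i)
\prod_{i\notin I}g(\bar\kappa_i).
\end{gathered}
\end{equation}
The point of the first lemma is that its exponent does not depend on $n$.

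\begin{lemma}\label{lem:crude}
For each $n$ there is $m$ such that $|M_t(b)|\les(1+t)^3|b|_m$ for $b\in\cS_n$ and
$t\le\lambda^{-5}$.
\end{lemma}

\begin{proof}
Consider profiles $h^i(\kappa)=g(\kappa)u_i(\theta,j)k^{\gamma_i}$ with
$|u_i|\le1$ and $|\gamma_i|\le2$. Fix $w\in\R^3$ and arbitrary real $t_i$. The
commutator $c_i(s)=[\an(h^i_{t_i,w}),V(s)]$ is multiplication by the matrix
$\alpha\cdot\la h^i_{t_i,w},f_{s,x}\ra$. Two integrations by parts in $\omega$ give
\[
\|c_i(s)\|\les\sup_{z\in\R^3}\int_{S^2}\la t_i-s-\theta\cdot z\ra^{-2}d\theta
\les\la t_i-s\ra^{-1}.
\]
For the last inequality, the integrand is $O(\la t_i-s\ra^{-2})$ when
$|z|\le|t_i-s|/2$, and the integral is always $O(\la z\ra^{-1})$.

The vectors $Y_S=\prod_{i\in S}\an(h^i_{t_i,w})\psi_s$ satisfy
\[
i\partial_sY_S=(H+\lambda V)Y_S+\lambda\sum_{i\in S}c_iY_{S\setminus\{i\}},
\]
and vanish at $s=0$ if $S\neq\emptyset$. By induction on $|S|$,
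\begin{equation}\label{eq:pull}
\Big\|\prod_{i\in S}\an(h^i_{t_i,w})\psi_t\Big\|
\le\|\psi_0\|\prod_{i\in S}\lambda\int_0^t\|c_i(s)\|\,ds\les\|\psi_0\|,
\end{equation}
because $\lambda\log(2+t)\les1$.

Now take $\gamma_i=0$. We want to replace $w$ by the position $x$ of the electron.
Let $\Box$ be a cube of side $1+t$. On $\Box$, $\psi_t$ agrees with the solution
$\psi^\Box_t$ whose initial value is $\psi_0$ restricted to the tripled cube
$3\Box$. Put $Y(w,x)=\prod_{i\in S}\an(h^i_{t_i,w})\psi_t^\Box(x)$. Derivatives in
$w$ multiply the profiles by components of $k$. So Sobolev's inequality in $w$ and
\eqref{eq:pull} give
\[
\int_\Box\|Y(x,x)\|^2dx\les\sum_{|\gamma|\le2}\int_\Box\int_{\R^3}
\|\partial_w^\gamma Y(w,x)\|^2dx\,dw\les(1+t)^3\|\psi_0\|^2_{L^2(3\Box)}.
\]
Summing over a partition of $\R^3$ into such cubes, we find
\begin{equation}\label{eq:local}
\Big\|\prod_{i\in S}\an(h^i_{t_i,x})\psi_t\Big\|\les(1+t)^{3/2},
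\end{equation}
uniformly in the $t_i$ and $u_i$.

Finally, extend $b(p+q_{I^c};\kappa)$ smoothly from $\Sigma^n$ to a periodic box in
$\R^{7n}$, and expand it in a Fourier series in these variables. For $m$ large, the
sum of the supremum norms in $p$ of the coefficients is $\les|b|_m$. Each Fourier
mode is a product of factors $e^{is_i\omega_i}u_i(\theta_i,j_i)$ with $|u_i|=1$.
Its contribution to \eqref{eq:normal} is therefore a pairing of two vectors of the
form \eqref{eq:local}, with $t_i=t+s_i$.
\end{proof}

Next we pass to fronts. Write a one-photon function as
$h(\omega,\theta,j)=(2\pi)^{-1/2}\int e^{i\omega u}\check h(u,\theta,j)\,du$. The
map $h\mapsto h_{t,x}$ translates $\check h$ by $t-\theta\cdot x$. Thus $u$ labels
the front $\{t-\theta\cdot x=u\}$, and the fronts with $u>t-\theta\cdot x$ have not
yet reached the point $x$ at time $t$.

For $r\ge1$, let $\chi_r$ be smooth and nondecreasing, equal to $0$ for $u\le r/2$
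and to $1$ for $u\ge r$. Let $\Nb_r(t,x)$ be the second quantization of
multiplication by $\chi_r(u-t+\theta\cdot x)$. It counts the excitations of the
fronts that are still far from the electron and moving toward it.

\begin{lemma}\label{lem:causal}
For every $N$, $\ \la\psi_t,\Nb_r(t,x)\psi_t\ra^{1/2}\les\lambda t\,r^{-N}$.
\end{lemma}

\begin{proof}
Let $z(t)=\la\psi_t,\Nb_r\psi_t\ra$. Then
\[
z'=\la\psi_t,(\partial_t\Nb_r+\alpha\cdot\nabla_x\Nb_r)\psi_t\ra
+\lambda\la\psi_t,i[V,\Nb_r]\psi_t\ra .
\]
On the sector with photons $(u_i,\theta_i,j_i)$, the first operator is
multiplication by
\[
-\sum_i\chi_r'(u_i-t+\theta_i\cdot x)\,(1-\alpha\cdot\theta_i).
\]
This matrix is nonpositive, since $(\alpha\cdot\theta_i)^2=1$. The commutator is
$[V,\Nb_r]=\alpha\cdot(\an-\an^*)\big((\chi_r(u)f)_{t,x}\big)$, and
\[
\|\an((\chi_r f)_{t,x})\psi_t\|\le\|\chi_r^{1/2}\check f\|\,z^{1/2}.
\]
By our assumption on $g$, $\check f$ decays rapidly in $u$. So
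$z'\les\lambda r^{-N}z^{1/2}$, and $z(0)=0$.
\end{proof}

The following consequence takes the place of the spectral gap in \cite{GB}.

\begin{lemma}\label{lem:dec}
For $n\ge1$ and every $N$ there is $m$ such that
\[
|M_t(e^{s\Lambda}b)|\les s^{-N}(1+t)^{n}|b|_m,\qquad b\in\cS_n,\ s\ge1,\ t\ge0 .
\]
\end{lemma}

\begin{proof}
Consider one term of \eqref{eq:normal}, with kernel $B=(e^{s\Lambda}b)_I$. Denote
the two vectors in it by $\Psi$ and $\Psi'$. They are square integrable functions
of their modes. By the Cauchy--Schwarz inequality, first in the modes and then in
$p$, the term is at most
\begin{equation}\label{eq:CS}
\sup_p\|B(p;\cdot)\|_{L^2}\,\|\Psi\|\,\|\Psi'\|.
\end{equation}
By \eqref{eq:N}, $\|\Psi\|\les(1+t)^{|I|}$ and $\|\Psi'\|\les(1+t)^{n-|I|}$.

Let $r=s^{1/2}$, and let $P$ be the projection onto $u\ge r$ in the first mode. We
claim that
\begin{equation}\label{eq:nonstat}
\sup_p\|(1-P)B(p;\cdot)\|_{L^2}\les s^{-N}|b|_m .
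\end{equation}
For $|p|\ge s^{1/8}$ this follows from the decay of $b$. For the other $p$, note
that $B$ is a sum of four smooth amplitudes, compactly supported in $\omega_1$,
multiplied by $e^{is\Delta}$, where
\[
\Delta=\sum_i\omega_i+\sigma'E(p-q_I)-\sigma E(p+q_{I^c}).
\]
Exactly one of the two energies depends on $\omega_1$. So
$\partial_{\omega_1}\Delta\gtrsim s^{-1/4}$ by \eqref{eq:vel}. For $u\le r$ and $s$
large, the phase $s\Delta-u\omega_1$ therefore has first derivative
$\gtrsim s^{3/4}+|u|$ and higher derivatives $O(s)$. Each integration by parts in
$\omega_1$ gains $(s^{3/4}+|u|)^{-2/3}$, and \eqref{eq:nonstat} follows.

It remains to treat $PB$. Suppose $1\in I$. Move $P$ onto $\Psi$ and use
\eqref{eq:CS}. Since $\Nb_r$ commutes with $\Nb$ and $0\le\Nb_r\le\Nb$,
\[
\|P\Psi\|^2\le\la\psi_t,\Nb_r\Nb^{|I|-1}\psi_t\ra
\le\la\psi_t,\Nb_r\psi_t\ra^{1/2}\la\psi_t,\Nb^{2|I|-1}\psi_t\ra^{1/2}
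\les r^{-4N}(1+t)^{2|I|}
\]
by Lemma \ref{lem:causal}. If $1\notin I$, change $\kappa_1$ into $\bar\kappa_1$.
The integral in $\omega_1$ becomes the inner product of $\overline{B(-\omega_1)}$
with $\Psi'$. The map $B(\omega_1)\mapsto\overline{B(-\omega_1)}$ commutes with
$P$, so we can move $P$ onto $\Psi'$ and argue in the same way.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:wick}]
We show by induction on $l\ge0$ that, for all $n$ and $\delta$, there are $m$ and
$R$ such that
\begin{equation}\label{eq:ind}
|M_t(b)|\les\lambda^{-\delta}\big(\lambda^n\mm(B_R)+\lambda^{l-15}\big)|b|_m .
\end{equation}
For $n=0$ this holds for every $l$, because $|M_t(b)|\le|b|_0\,\mm(B_1)$. For $l=0$
it follows from Lemma \ref{lem:crude}.

Assume it for $l$, and let $n\ge1$. Choose $m_0$ and $R_0$ that work for
$\delta/2$ and the degrees $n-1,n,n+1$. Put $L=\lambda^{-\delta/(2m_0+2)}$ and
$L'=\min(L,t)$. By \eqref{eq:heis},
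\[
M_t(b)=M_{t-L'}(e^{L'\Lambda}b)
+\int_0^{L'}M_{t-s}\big((i\alpha\cdot\xi+\lambda\cC+\lambda\cD)e^{s\Lambda}b\big)ds .
\]
The first term vanishes if $L'=t$. Otherwise it is $O(\lambda^{l+1}|b|_m)$ for some
$m\ge m_0$, by Lemma \ref{lem:dec}. By the induction hypothesis, the integral is at
most a constant times
\[
\lambda\cdot L^{m_0+1}\lambda^{-\delta/2}
\big(\lambda^{n-1}\mm(B_{R_0+\omega_0})+\lambda^{l-15}\big)|b|_{m_0}.
\]
This is \eqref{eq:ind} for $l+1$. Taking $l$ large proves \eqref{eq:size}.

For \eqref{eq:aver}, choose $m_0$ so that \eqref{eq:size} holds with $\delta/2$ and
$N+1$ in the degrees $n-1,n,n+1$, and define $L$ as above. Let
$b^L=\int_0^Le^{s\Lambda}b\,ds$. Then
$|b^L|_{m_0}\les\lambda^{-\delta/2}|b|_{m_0}$, and
\[
b-\lambda\cR b=-\cL b^L+(\lambda\cC+i\alpha\cdot\xi)b^L+e^{L\Lambda}b
-\lambda\int_L^\infty\cD e^{s\Lambda}b\,ds .
\]
Apply $M_s$ and integrate over $[0,t]$. The first term gives $-M_t(b^L)$. It and
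the second term satisfy the required bound by \eqref{eq:size}, because $\cC b^L$
has degree $n+1$ and $|\xi|\le\lambda^2$. The last two terms contribute
$O(\lambda^N|b|_m)$ for $m$ large, by Lemmas \ref{lem:dec} and \ref{lem:R}.
\end{proof}

\subsection{Identification of the scattering operator}

\begin{proof}[Proof of Proposition \ref{prop:ident}]
In Steps 1--3 we assume that $g$ vanishes for $\omega$ near $0$. We switch the
coupling on slowly and compute the same Dyson coefficients in two ways. Step 4
removes the assumption.

\emph{Step 1: the Heisenberg picture.} Let $\eta>0$ and
$\tilde V(t)=e^{itH}V(t)e^{-itH}$. Define the Fourier multiplier
\[
Y_n=\int_{0>t_1>\dots>t_n}e^{\eta\sum t_i}\,
\E\big\{i[\tilde V(t_n),\dots i[\tilde V(t_1),a(\pp)]\dots]\big\}\,dt_1\cdots dt_n .
\]
It is the coefficient of $\lambda^n$ in the averaged evolution of $a(\pp)$ from
time $-\infty$ to time $0$ with coupling $\lambda e^{\eta t}$. Put
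$G_\eta=(\eta-\Lambda)^{-1}=\int_0^\infty e^{-\eta s}e^{s\Lambda}ds$. Use the
calculus \eqref{eq:heis} with $\xi=0$, and integrate over the gaps between
consecutive times. The result is
\begin{equation}\label{eq:Y}
2\eta\,\cP Y_2=\cP\cD G_\eta\cC a,\qquad
4\eta\,\cP Y_4=\cP\cD G_\eta(\cD G_{2\eta}\cC+\cC G_{2\eta}\cD)G_{3\eta}\cC a .
\end{equation}

\emph{Step 2: the Schr\"odinger picture.} Fix $p$ and $\sigma$; constants in this
step may depend on them. Let $H_f$ and $P_f$ be the second quantizations of
$\omega$ and $k$. We keep only modes in the support of $g$. The total momentum
$\pp+P_f$ is conserved. On its fiber over $p$, which is $\CC^4\otimes\cF$, the free
Hamiltonian, the interaction and the observable are
\[
H_0=H(p-P_f)+H_f,\qquad V=\alpha\cdot A(0,0),\qquad \mathbf a=a(p-P_f).
\]
Let $\iota$ be the map $u\mapsto u\otimes\Omega$ on
$\operatorname{ran}\Pi_\sigma(p)$, and let $a_\sigma$ be the restriction of $a(p)$
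to that space. Doing the time integrals in the Dyson series gives
\[
\iota^*Y_n(p)\iota=\sum_{i=0}^n\Psi_i^*\mathbf a\Psi_{n-i},\qquad
\Psi_0=\iota,\quad\Psi_n=R_nV\Psi_{n-1},\quad R_n=(\sigma E+in\eta-H_0)^{-1}.
\]
This holds for all bounded diagonal $a$. For $a=1$ and $n\ge1$ the sum is zero.

On the one-photon sector, $R_n$ is bounded and $R_3-R_1=O(\eta)$, by
\eqref{eq:div}. Thus $\Psi_1=O(1)$. Put $z_n=\iota^*\Psi_n$. The vacuum component
of $\Psi_2$ is $\iota z_2$ plus an $O(1)$ vector in the other band, and
$z_2=O(\eta^{-1})$. Its two-photon component is
\[
\Xi=\frac12\sum_{\sigma'}\iint
\frac{g(\kappa)g(\kappa')\,T_\eta}{2i\eta-\Delta_{\sigma\sigma'}}\,
\an^*(\kappa)\an^*(\kappa')\,\iota\,d\kappa\,d\kappa' .
\]
Here $T_\eta=T+O(\eta)$ is \eqref{eq:T} with $\sigma E+i\eta$ in place of
$\sigma E$ in the denominators. Now $\partial_\omega\Delta_{\sigma\sigma'}\gtrsim1$
and $4\eta/(\Delta^2+4\eta^2)\to2\pi\delta(\Delta)$. So $\Xi=O(\eta^{-1/2})$ and
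\begin{equation}\label{eq:golden}
\lim_{\eta\to0}4\eta\,\Xi^*\mathbf a\,\Xi=\pi\sum_{\sigma'}\iint
\rho(\kappa)\rho(\kappa')\delta(\Delta_{\sigma\sigma'})\,T^*a(p')T\,
d\kappa\,d\kappa'.
\end{equation}

Extend $J$ to $\CC^4\otimes\cF$ by complex conjugation of the photon wave
functions. It commutes with $H_0$ and $V$. So the map $Z\mapsto JZ^*J^{-1}$ fixes
$V$ and each $R_n$, and it reverses products. By \eqref{eq:kramers}, $\iota^*Z\iota$
is a scalar whenever $Z$ is a palindromic product of such operators. In particular
$z_2=(2i\eta)^{-1}\iota^*VR_1V\iota$ is a scalar. Taking $a=1$ and $n=2$ gives
$2\operatorname{Re}z_2=-\Psi_1^*\Psi_1=O(1)$. It follows that
\begin{equation}\label{eq:Y2}
\cP Y_2(p)=O(1).
\end{equation}

Next consider $z_4=(4i\eta)^{-1}\iota^*VR_3VR_2VR_1V\iota$, and split
$R_2=(2i\eta)^{-1}\iota\iota^*+R_2'$. The first part gives a product of two
scalars. In the second part $R_2'VR_1V\iota=O(\eta^{-1/2})$. So replacing $R_3$ by
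$R_1$ changes $z_4$ by $O(\eta^{-1/2})$, and the product becomes palindromic. Thus
$z_4$ is a scalar up to $O(\eta^{-1/2})$.

The one-photon component of $\Psi_3$ is $z_2\Psi_1+O(\eta^{-1/2})$. Therefore
\[
\Psi_1^*\mathbf a\Psi_3+\Psi_3^*\mathbf a\Psi_1
=2\operatorname{Re}z_2\,\Psi_1^*\mathbf a\Psi_1+O(\eta^{-1/2})=O(\eta^{-1/2}).
\]
Also $\Psi_2^*\mathbf a\Psi_2=|z_2|^2a_\sigma+\Xi^*\mathbf a\,\Xi+O(1)$, since $a$
is diagonal. Adding the five terms, we get
\[
\iota^*Y_4\iota=Z_\eta a_\sigma+\Xi^*\mathbf a\,\Xi+O(\eta^{-1/2}),
\]
where the scalar $Z_\eta$ does not depend on $a$. The case $a=1$ shows that
$Z_\eta=-\Xi^*\Xi+O(\eta^{-1/2})$. With \eqref{eq:golden} we conclude that
\begin{equation}\label{eq:Y4}
\lim_{\eta\to0}4\eta\,\cP Y_4(p)=\cQ a(p).
\end{equation}

\emph{Step 3: comparison.} The expressions in \eqref{eq:Y} involve the symbols only
for frequencies bounded away from zero. There $G_\eta\cC a=a_1+O(\eta)$ in every
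norm $|\cdot|_m$, by \eqref{eq:div}, uniformly for $a$ in bounded sets. So
\eqref{eq:Y} and \eqref{eq:Y2} give $\cP\cD a_1=0$. Consequently
\begin{equation}\label{eq:small}
\cP\cD G_\eta\cC a'=O(\eta)
\end{equation}
for $a'$ in any bounded set of diagonal symbols in $\cS_0$.

On $\cS_0$, $G_{2\eta}$ equals $(2\eta)^{-1}$ on diagonal symbols and
$-\Lambda^{-1}+O(\eta)$ on cross modes. Hence
$G_{2\eta}\cD G_{3\eta}\cC a=a_2+a'_\eta+O(\eta)$, with $a'_\eta$ diagonal and
bounded in $\cS_0$. By \eqref{eq:small}, the contribution of $a'_\eta$ to
\eqref{eq:Y} tends to zero. Finally $\cD G_\eta\to\cR$, uniformly on bounded sets,
by Lemma \ref{lem:R}. So $4\eta\,\cP Y_4\to\cP(\cR^2\cC a_1+\cR\cC a_2)$, and
\eqref{eq:Y4} gives \eqref{eq:ident}.

\emph{Step 4: soft photons.} Let $\chi$ be smooth and even, with values in $[0,1]$,
equal to $0$ near $0$ and to $1$ outside $[-1,1]$. Put
$\chi_\delta(\omega)=\chi(\omega/\delta)^2$. The proposition holds for
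$\chi_\delta\rho$, and we mark the corresponding objects with the index $\delta$.
As $\delta\to0$, $\cD_\delta a_1\to\cD a_1$ in $\cS_0$. So $\cP\cD a_1=0$ and
$a_{2,\delta}\to a_2$. By Lemma \ref{lem:rate} and dominated convergence,
$\cQ_\delta a\to\cQ a$ pointwise and boundedly. It remains to pass to the limit on
the left side of \eqref{eq:ident}, which we do weakly.

Let $c\in C_c^\infty(\R^3)$ be diagonal and $b\in\cS_1$. A shift of $p$ gives
\[
\int\tr(c\,\cD b)\,dp=\iint\tr(\tilde c\,b)\,dp\,d\kappa,\qquad
\tilde c=i\big(\rho(\kappa)c(p)\alpha_\kappa-\rho(\bar\kappa)\alpha_\kappa c(p-k)\big).
\]
At $\omega=0$ we have $\tilde c=i\rho\,[c,\alpha_\kappa]$. So the argument after
\eqref{eq:div} shows that
\[
c_1=i\sum_{\sigma,\sigma'}
\frac{\Pi_\sigma(p)\,\tilde c\,\Pi_{\sigma'}(p-k)}{\Delta_{\sigma\sigma'}}
\]
is smooth and compactly supported in $(p,\omega)$, uniformly in $(\theta,j)$.
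Replace $b$ by $G_\eta b$ and let $\eta\to0$. Dominated convergence gives
\begin{equation}\label{eq:dual}
\int\tr(c\,\cR b)\,dp=\iint\tr(c_1b)\,dp\,d\kappa .
\end{equation}
For $\cR_\delta$ the same formula holds with $\chi_\delta c_1$ in place of $c_1$.
This settles the term $\cR\cC a_2$.

For the other term, apply \eqref{eq:dual} to
$b=\lim_{\eta\to0}\cD_\delta G_\eta\cC a_1$, and shift $p$ once more. We find that
$\int\tr(c\,\cR_\delta^2\cC a_1)\,dp$ is a finite sum of terms
\[
\lim_{\eta\to0}\iiint\chi_\delta(\omega_1)\chi_\delta(\omega_2)\,
\frac{F(p,\kappa_1,\kappa_2)}{\eta-i\Delta_{\sigma\sigma'}}\,
dp\,d\kappa_1\,d\kappa_2 .
\]
Here $F$ does not depend on $\delta$ or $\eta$, has compact support, and is bounded
and uniformly Lipschitz in $(\omega_1,\omega_2)$. The corresponding expression for
$\rho$ is obtained by dropping the cutoffs. Write
\[
1-\chi_\delta(\omega_1)\chi_\delta(\omega_2)
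=(1-\chi_\delta(\omega_1))+\chi_\delta(\omega_1)(1-\chi_\delta(\omega_2)).
\]
Integrate first in $\omega_2$ in the first term, and first in $\omega_1$ in the
second. Both partial derivatives of $\Delta_{\sigma\sigma'}$ are bounded below on
bounded sets. So we can take $z=\Delta_{\sigma\sigma'}$ as the variable of this
first integration. It becomes $\int F_1(z)(\eta-iz)^{-1}dz$, where $F_1$ is
bounded, has bounded support, and has Lipschitz constant $O(1/\delta)$. This is
$O(\log(1/\delta))$, uniformly in $\eta$. The other frequency ranges over
$[-\delta,\delta]$. The difference is therefore $O(\delta\log(1/\delta))$, which
completes the proof.
\end{proof}

\subsection{Cross modes}

Let $a\in\cS_0$ with $\cP a=0$, and put $b=\Lambda^{-1}a$. Then
$\eps a=\eps\cL b-\eps\lambda\,\cC b-i\eps^2\alpha\cdot\zeta\,b$. By
\eqref{eq:heis} and \eqref{eq:size},
\[
\Big|\int_0^\tau M_{s/\eps}(a)\,ds\Big|\les\lambda^{2-\delta}\la\zeta\ra|a|_m,
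\qquad\tau\le\tau_0,
\]
for $|\zeta|\le\lambda^{-2}$. For larger $\zeta$ the bound is trivial. Integrating
in $\zeta$ and using \eqref{eq:quant} proves \eqref{eq:cross} for Schwartz symbols.
Here and below we use that all bounds are uniform in $\psi_0$, and that the norm of
an operator is at most twice its numerical radius. The general case follows by
density.

\subsection{Convergence of the expectation}

By Proposition \ref{prop:ident}, $\cQ$ preserves the diagonal Schwartz functions of
$(y,p)$. They are dense in $\mathcal X$, so $\cQ$ is bounded on $\mathcal X$ by
Lemma \ref{lem:rate}. They are also invariant under the free transport group. Hence
they form a core for its generator, and therefore for $\cA$.

We conclude by the usual argument for the convergence of semigroups
\cite[Chapter 1]{EK}. Put
\[
\Theta_\tau(a)=\la\psi_0,\Phi_{\tau/\eps}(\Op(a))\psi_0\ra,\qquad
\cE_\tau(a)=\Theta_\tau(a)-\Theta_0(a)-\int_0^\tau\Theta_s(\cA a)\,ds .
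\]
Let $a$ belong to the core. Apply \eqref{eq:weak} to $\hat a(\zeta,\cdot)$,
integrate in $\zeta$, and use \eqref{eq:quant} for $a$ and $\cA a$. This shows that
$\cE_\tau(a)\to0$, uniformly in $\psi_0$ and $\tau\le\tau_0$. The functionals
$\cE_\tau$ are uniformly bounded in the graph norm of $\cA$. So the convergence
holds on the whole domain of $\cA$, uniformly on its compact subsets.

Let $s\mapsto a_s$ be any curve that is $C^1$ in the graph norm. Differentiating
$(\Theta_s-\cE_s)(a_{\tau-s})$ in $s$ gives
\begin{equation}\label{eq:compare}
\Theta_\tau(a_0)-\Theta_0(a_\tau)=\cE_\tau(a_0)
+\int_0^\tau\big[\cE_s(\dot a_{\tau-s})
+\Theta_s(\cA a_{\tau-s}-\dot a_{\tau-s})\big]ds .
\end{equation}
Take $a_s=e^{s\cA}a$ with $a$ in the domain of $\cA^2$. The last term vanishes and
the others tend to zero. This proves \eqref{eq:main} on a dense subspace, and hence
on $\mathcal X$. Theorem \ref{thm:main} is proved. \qed

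\subsection{Tightness in momentum}

\begin{lemma}\label{lem:tail}
Let $\hat\psi_0$ be supported in a fixed ball. For all $\tau_0$ and $N$,
\[
\sup_{t\le\tau_0/\eps}\|1_{|\pp|\ge1/\lambda}\psi_t\|^2\les\lambda^N .
\]
\end{lemma}

\begin{proof}
Take $t_*=\tau_0/\eps$ and write $\mm_K=\mm(\{|p|\ge K\})$. Let $a=\chi(p/K)$,
where $0\le\chi\le1$, $\chi=1$ on the unit ball and $\chi=0$ outside the ball of
radius two. For $K$ large, $M_0(a)=1$ and $|a|_m\les K^m$. A collision changes $p$
by at most $2\omega_0$, so $\cQ a$ is $O(1/K)$ and is supported in $|p|\ge K/2$.
The second part of Proposition \ref{prop:weak}, with $\delta=1/2$ and $N+1$, gives
an $m\ge1$ such that
\[
\mm_{2K}\le\sup_{t\le t_*}(1-M_t(a))
\les K^{-1}\mm_{K/2}+(\lambda^{3/2}\mm_{K/2}+\lambda^{N+1})K^m .
\]
For $\lambda^{-1/(2m)}\le K\le\lambda^{-1/m}$ this reads
$\mm_{2K}\les\lambda^{1/(2m)}\mm_{K/2}+\lambda^N$. Iterate it $2mN$ times, starting
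from the lower end of this range.
\end{proof}

\subsection{Convergence of the second moment}

We now prove Theorem \ref{thm:self}. By linearity we may take $a\ge0$. Put
$O=\Op(a)$, $t=\tau/\eps$ and $F=\eps^3\Tr(O\Gamma_t)$. Then $\|O\|\les1$ and
$\Tr O\les\eps^{-3}$, and the range of $O$ consists of functions with momentum in a
fixed ball.

\emph{The mean.} Let $a_\tau=e^{\tau\cA}a\ge0$, $Y=\Op(a_\tau)$ and $Z=\Phi_t(O)$.
Since $\rho$ is even, the reversal symmetry of Section \ref{sec:comments} shows
that the functions $\tr\Pi_\sigma a_\tau$ solve a transport equation with a
symmetric kernel and bounded rates. So $\int\tr a_\tau$ is conserved, and
$\Tr Y=\Tr O=\Tr Z$. By Theorem \ref{thm:main}, $\eta=\|Y-Z\|\to0$. Since
$Y-Z\le Y$, the min-max principle gives
\[
\|Y-Z\|_1=2\Tr(Y-Z)_+\le2\Tr\min(Y,\eta).
\]
Compute the last trace with coherent states and apply Jensen's inequality. It is at
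most $(2\pi\eps)^{-3}\int\min(\tilde a,4\eta)\,dy\,dp$, where
$\tilde a=\tr\la\phi_{y,p},Y\phi_{y,p}\ra$. The function $\tilde a$ is the
convolution of $\tr a_\tau$ with an approximate identity, so it converges in $L^1$.
Hence $\eps^3\|Y-Z\|_1\to0$, and $\E F-\eps^3\Tr(Y\Gamma)\to0$ uniformly in
$\Gamma$.

\emph{The variance.} We use the Gaussian Poincar\'e inequality
\cite[Chapter 5]{Bo}, as is done for random Schr\"odinger operators in \cite{BDH}.
It bounds the variance by the mean square of the gradient in the Cameron--Martin
space. The Cameron--Martin norm controls the supremum norm of $A$, so $F$ is
Lipschitz in these directions. Put $O_s=U(s,t)OU(s,t)^*$. By Duhamel's formula, the
derivative of $F$ in the direction $A'$ is
$-i\lambda\eps^3\int_0^t\Tr(\alpha\cdot A'(s)[\Gamma_s,O_s])\,ds$. With
\eqref{eq:cov} and the Cauchy--Schwarz inequality in $s$, we get
\begin{equation}\label{eq:var}
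\operatorname{Var}F\les\lambda^2\eps^6t^2\sup_{s\le t}\E\int\rho(\kappa)
\big|\Tr\big(\alpha_\kappa e^{-ik\cdot x}[\Gamma_s,O_s]\big)\big|^2d\kappa .
\end{equation}
Let $P=1_{|\pp|<1/\lambda}$. Split $[\Gamma_s,O_s]=Z_1+Z_2$, where
$Z_1=\Gamma_sO_sP-PO_s\Gamma_s$.

Since $g=0$ at $\omega=0$, we have $\rho\les\omega^2$. So the image of
$\rho\,d\kappa$ under $\kappa\mapsto k$ has a bounded density. In terms of the
kernel of $Z_1$ in momentum space, the trace is
$\int\tr(\alpha_\kappa Z_1(p+k,p))\,dp$, and $p$ ranges over a set of volume
$O(\lambda^{-3})$. Therefore $Z_1$ contributes to the integral in \eqref{eq:var} at
most $C\lambda^{-3}\|Z_1\|_{\rm HS}^2\les\lambda^{-3}\eps^{-3}$.

For $Z_2$ we have $\|Z_2\|_1^2\le4\Tr O\cdot\Tr((1-P)O_s)$. We apply Lemma
\ref{lem:tail} backward in time. Let $(S\psi)(x)=\gamma^5\psi(-x)$. This unitary
operator commutes with $P$. The family $r\mapsto SU(t-r,t)S^*$ is the propagator of
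\eqref{eq:dirac} for the field $-A(t-r,-x)$, which has the same law as $A$. Hence
$\E\Tr((1-P)O_s)\les\lambda^N\eps^{-3}$ for every $N$. Altogether,
\[
\operatorname{Var}F\les\lambda^2\eps^4\big(\lambda^{-3}\eps^{-3}
+\lambda^N\eps^{-6}\big)\les\lambda^3
\]
for $N$ large. Theorem \ref{thm:self} is proved. \qed

\section{Longer times}\label{sec:long}

Proposition \ref{prop:weak} is valid beyond the kinetic time. We use it to show
that an electron in black-body radiation thermalizes and diffuses. Let $\rho$ be
given by \eqref{eq:planck}, with $\varphi$ supported in $(-1,1)$ and
$\varphi(0)\ne0$. The cutoff is thus at the rest energy of the electron. An
interband collision needs $|\omega+\omega'|\ge2$, so the two bands decouple in
\eqref{eq:Q}. Let $\mu_\beta$ be the Maxwell--J\"uttner probability measure,
proportional to $e^{-\beta E(p)}dp$.

\begin{theorem}\label{thm:long}
There are $c_0>0$ and $D\in(0,\infty)$ with the following property. Let
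$\psi_0=\Pi_+(\pp)\psi_0$ be a fixed unit vector, and let $t=t(\lambda)$ satisfy
\[
\lambda^4t\to\infty,\qquad t\le\lambda^{-4-c_0}.
\]
As $\lambda\to0$, the distribution of the momentum in the state $\psi_t$ converges
weakly to $\mu_\beta$. The distribution of $\lambda^2x/\sqrt t$ converges weakly to
the centered Gaussian law with covariance $2DI$.
\end{theorem}

For scalar $u$ we have $\cQ(u\Pi_+)=(\cQ_+u)\Pi_+$, where $\cQ_+=\cK-\nu$ generates
a jump process $p_s$ with bounded rate $\nu=\nu_+$ and jumps of size at most two.
The diffusion constant is $D=\la v_1,(-\cQ_+)^{-1}v_1\ra_{L^2(\mu_\beta)}$.

We first compute the kernel of $\cK$. Put $q=p-p'$ and $q_0=E-E'$, so that
$|q_0|<|q|$. The measure $\delta(q-\omega\theta-\omega'\theta')\,d\theta\,d\theta'$
has mass $2\pi/(|q||\omega\omega'|)$ if $|q|,|\omega|,|\omega'|$ are the sides of a
triangle, and vanishes otherwise. When $\omega+\omega'=q_0$, the triangle condition
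is $|\omega-\omega'|\ge|q|$. So \eqref{eq:KN} gives
\begin{equation}\label{eq:kernel}
\cK(p,p')=\frac{2\pi^2}{EE'|q|}\int_{|\omega-\omega'|\ge|q|}
\frac{\rho(\omega)\rho(\omega')}{|\omega\omega'|}\,\bar X\,d\omega,\qquad
\omega'=q_0-\omega,
\end{equation}
where $\bar X\ge1$ is the average of $X$ over the rotations of the triangle about
$q$.

\begin{lemma}\label{lem:holder}
There are $\gamma,C>0$ such that, for $K\ge1$ and $|p|,|\tilde p|\le K$,
\[
\int|\cK(p,p')-\cK(\tilde p,p')|\,dp'\le CK^C|p-\tilde p|^\gamma .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:vel}, in \eqref{eq:kernel} we have
$|\omega|,|\omega'|\ge(|q|-|q_0|)/2\gtrsim|q|/K^2$. Thus
$|\omega'/\omega|^{\pm1}\les K^2$. Also $K^{-1}\les\ell,\ell'\les K$. So
$X\les K^4$ and $\cK\les K^6|q|^{-2}$. The region $|q|\le\delta$ therefore has mass
$O(K^6\delta)$.

In the region $|q|\ge\delta$, parametrize the integral by
$|\omega-\omega'|-|q|$, the sign of $\omega$, and the angle of rotation about $q$
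in a locally smooth frame. For fixed parameters, $\omega$, $\omega'$ and the cosines
of the angles that $\theta,\theta'$ make with $q$ are Lipschitz in $p$, with
constants $\les(K/\delta)^C$. So $\theta,\theta'$ and the whole integrand are
H\"older continuous of order $1/2$, with constants of the same form. For
$|p-\tilde p|\le\delta/2$, the integral in the lemma is thus
$\les K^C(\delta+\delta^{-C}|p-\tilde p|^{1/2})$. Take $\delta$ to be a small power
of $|p-\tilde p|$.
\end{proof}

\begin{lemma}\label{lem:clt}
We have $0<D<\infty$. If $p_0$ has a density, $\zeta_0\in\R^3$ and $u$ is bounded,
then
\[
\lim_{\tau\to\infty}\E\Big\{\exp\Big(\frac i{\sqrt\tau}\int_0^\tau
\zeta_0\cdot v(p_s)\,ds\Big)u(p_\tau)\Big\}=e^{-D|\zeta_0|^2}\mu_\beta(u).
\]
\end{lemma}

\begin{proof}
Since $\rho(-\omega)=e^{-\beta\omega}\rho(\omega)$, the reversal symmetry shows
that the process is reversible with respect to $\mu_\beta$. Its Dirichlet form is
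$\mathfrak d(u)=\frac12\iint\cK(p,p')|u(p')-u(p)|^2dp'\,d\mu_\beta(p)$.

Choose $\delta>0$ such that $\rho>0$ on $[-3\delta,3\delta]$. Keeping only
$\omega\in[\delta,2\delta]$ in \eqref{eq:kernel} gives $\cK\gtrsim1/(EE')$ for
$|q|\le\delta$. Partition $\R^3$ into equal cubes, so small that the union of two
neighbors has diameter at most $\delta$. Let $\bar u$ be the average of $u$ over a
cube at the origin. A cube $\Box$ at distance $R$ from the origin is joined to that
cube by a chain of $O(\la R\ra)$ neighbors inside $\{|p|\le R+C\}$. Between
neighbors in this chain, $e^{-\beta E}\cK\gtrsim e^{-\beta R}\la R\ra^{-2}$. Hence
\[
\int_\Box|u-\bar u|\,dp\les\la R\ra^2e^{\beta R/2}\,\mathfrak d(u)^{1/2}.
\]
Multiply by $e^{-\beta R}$ and sum over the cubes. This gives
$\|u-\bar u\|_{L^1(\mu_\beta)}\les\mathfrak d(u)^{1/2}$.

So the process is ergodic. Since $v$ is bounded and has mean zero, we also get
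$|\mu_\beta(vu)|\les\mathfrak d(u)^{1/2}$, which means that $D<\infty$. We have
$D>0$ because $\cQ_+$ is bounded.

The theorem of Kipnis and Varadhan \cite{KV} concerns a stationary, ergodic,
reversible Markov process with generator $\cQ_+$, and a real $F\in L^2(\mu_\beta)$
with $|\mu_\beta(Fu)|\les\mathfrak d(u)^{1/2}$. It states that
$\tau^{-1/2}\int_0^\tau F(p_s)\,ds$ converges in law to a centered Gaussian of
variance $2\la F,(-\cQ_+)^{-1}F\ra$. With $F=\zeta_0\cdot v$ and rotation
invariance, this is the lemma for $u=1$ and $p_0$ of law $\mu_\beta$.

In general, remove the intervals $[0,s_0]$ and $[\tau-s_0,\tau]$ from the integral.
This costs $O(s_0/\sqrt\tau)$. By ergodicity and the spectral theorem, as
$s_0\to\infty$ the law of $p_{s_0}$ converges to $\mu_\beta$ in total variation,
and $e^{s_0\cQ_+}u\to\mu_\beta(u)$ in $L^1(\mu_\beta)$. Let $\tau\to\infty$ and then
$s_0\to\infty$.
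\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:long}]
Let $\tau=\eps t\le\lambda^{-c_0}$, where $c_0\le1$ will be chosen below. Fix
$u\in C_c^\infty(\R^3)$ and $\zeta_0\in\R^3$, and put $\zeta=\zeta_0/\sqrt\tau$. Let
\[
u_s(p)=\E_p\Big\{\exp\Big(i\int_0^s\zeta\cdot v(p_r)\,dr\Big)u(p_s)\Big\},
\qquad\text{so that}\qquad \dot u_s=(i\zeta\cdot v-\nu)u_s+\cK u_s .
\]
Both $u_s$ and $\dot u_s$ are uniformly bounded. Set $K=\lambda^{-2c_0}$. To reach
the support of $u$ from $|p|\ge K/2$, the process needs $\gtrsim K$ jumps. So in
that region $u_s$ and $\dot u_s$ are $O(\lambda^N)$ for every $N$, when $s\le\tau$.
On $|p|\le3K$, Lemma \ref{lem:holder} shows that $\cK u_s$ and $\nu=\cK1$ have
$C^\gamma$ norm $\les K^C$. By Duhamel's formula for the multiplier
$i\zeta\cdot v-\nu$, and since $s\le K$, the same holds for $u_s$ and $\dot u_s$.
The exponents $C$ do not depend on $c_0$.

Mollify $u_s$ at a scale $\eta<1$, and multiply it by $\chi(p/K)$, with $\chi$ as
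in Lemma \ref{lem:tail}. Call the result $\tilde u_s$, and put
$a_s=\tilde u_s\Pi_+$. The operator $\cA_\zeta$ is bounded in the supremum norm, so
\[
\|\tilde u_s-u_s\|_\infty+\|\dot a_s-\cA_\zeta a_s\|_\infty
\les K^C\eta^\gamma+\lambda^2,\qquad |a_s|_m+|\dot a_s|_m\les(K/\eta)^m .
\]
Apply the identity \eqref{eq:compare} with $\Theta_s=M_{s/\eps}$ and with
$\cA_\zeta$ in place of $\cA$. Estimate $\cE_s$ by \eqref{eq:weak} with
$\delta=1/2$, which fixes $m$. We obtain
\[
|M_t(u\Pi_+)-M_0(u_\tau\Pi_+)|\les K^C\big(\eta^\gamma+\lambda\eta^{-m}\big).
\]
Choose $\eta=\lambda^{1/(2m)}$, and then $c_0$ so small that the right side tends
to zero.

Since $\xi=\eps\zeta\to0$, $M_0(u_\tau\Pi_+)$ differs by $o(1)$ from the integral
of $u_\tau$ against the momentum distribution of $\psi_0$. Also
$\xi=\lambda^2\zeta_0/\sqrt t$. Lemma \ref{lem:clt} now gives
\[
\big\la\psi_t,e^{i\lambda^2\zeta_0\cdot x/\sqrt t}\,(u\Pi_+)(\pp)\,\psi_t\big\ra
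\to e^{-D|\zeta_0|^2}\mu_\beta(u).
\]
Take $\zeta_0=0$ and let $u$ increase to $1$. This shows that the momentum is tight
and that $\|\Pi_-(\pp)\psi_t\|\to0$. The first claim follows. We may then replace
$u\Pi_+$ by $1$, and L\'evy's continuity theorem gives the second claim.
\end{proof}

\section{Conclusion and further discussions}\label{sec:concl}

For a field that solves Maxwell's equations, the kinetic time of the Dirac equation
is $\lambda^{-4}$, and the limit is the transport equation of two-photon processes.
The independence needed in the derivation is supplied by the wave equation itself.
The Planck distribution causes no infrared divergence, because the first corrector
is regular at zero frequency.

The results have the following limits. The ultraviolet cutoff is fixed. For
quantized radiation we work with the one-particle Dirac theory, in which the
negative band is empty. The interband term then describes decay into that band; it
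is absent when $\omega_0\le1$, as in Section \ref{sec:long}. The filled Dirac sea is
treated only in a classical field, which does not react to the particles.
Self-averaging is proved for gases and not for a single wave function. The
radiation may be anisotropic and linearly polarized, but circular polarization is
excluded: it breaks the symmetry $J$, and we expect it to make the spin precess on
the shorter time scale $\lambda^{-2}$. Finally, the method needs a medium that
moves faster than the particle, and it gives no information on static fields.

Two natural next steps are non-Gaussian radiation, and a positive density of
electrons coupled to the quantized field. In the latter case the photon
distribution should obey a kinetic equation of its own.

\begin{thebibliography}{99}

\bibitem{Arai} {\sc A.~Arai}, {\em A particle-field Hamiltonian in relativistic
quantum electrodynamics}, J. Math. Phys., 41 (2000), pp.~4271--4283.

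\bibitem{BPR} {\sc G.~Bal, G.~Papanicolaou, and L.~Ryzhik}, {\em Radiative
transport limit for the random Schr\"odinger equation}, Nonlinearity, 15 (2002),
pp.~513--529.

\bibitem{BDH} {\sc A.~Black, R.~Drogin, and F.~Hern\'andez}, {\em Self-consistent
equations and quantum diffusion for the Anderson model}, arXiv:2506.06468 (2025).

\bibitem{Bo} {\sc V.~I. Bogachev}, {\em Gaussian Measures}, American Mathematical
Society, 1998.

\bibitem{BW} {\sc G.~Breit and J.~A. Wheeler}, {\em Collision of two light quanta},
Phys. Rev., 46 (1934), pp.~1087--1091.

\bibitem{Bu} {\sc D.~Buchholz}, {\em Collision theory for massless bosons}, Comm.
Math. Phys., 52 (1977), pp.~147--173.

\bibitem{DF} {\sc W.~De~Roeck and J.~Fr\"ohlich}, {\em Diffusion of a massive
quantum particle coupled to a quasi-free thermal medium}, Comm. Math. Phys., 303
(2011), pp.~613--707.

\bibitem{DK} {\sc W.~De~Roeck and A.~Kupiainen}, {\em Diffusion for a quantum
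particle coupled to phonons in $d\ge3$}, Comm. Math. Phys., 323 (2013),
pp.~889--973.

\bibitem{Erdos} {\sc L.~Erd\H{o}s}, {\em Linear Boltzmann equation as the long time
dynamics of an electron weakly coupled to a phonon field}, J. Stat. Phys., 107
(2002), pp.~1043--1127.

\bibitem{ESY} {\sc L.~Erd\H{o}s, M.~Salmhofer, and H.-T. Yau}, {\em Quantum
diffusion of the random Schr\"odinger evolution in the scaling limit}, Acta Math.,
200 (2008), pp.~211--277.

\bibitem{EY} {\sc L.~Erd\H{o}s and H.-T. Yau}, {\em Linear Boltzmann equation as
the weak coupling limit of a random Schr\"odinger equation}, Comm. Pure Appl.
Math., 53 (2000), pp.~667--735.

\bibitem{EK} {\sc S.~N. Ethier and T.~G. Kurtz}, {\em Markov Processes:
Characterization and Convergence}, Wiley, 1986.

\bibitem{Fo} {\sc G.~B. Folland}, {\em Harmonic Analysis in Phase Space}, Princeton
University Press, 1989.

\bibitem{FGS} {\sc J.~Fr\"ohlich, M.~Griesemer, and B.~Schlein}, {\em Asymptotic
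completeness for Compton scattering}, Comm. Math. Phys., 252 (2004), pp.~415--476.

\bibitem{GB} {\sc Y.~Gu and G.~Bal}, {\em Radiative transport limit of Dirac
equations with random electromagnetic field}, arXiv:1210.3572 (2012).

\bibitem{JP} {\sc V.~Jak\v{s}i\'c and C.-A. Pillet}, {\em On a model for quantum
friction II. Fermi's golden rule and dynamics at positive temperature}, Comm. Math.
Phys., 176 (1996), pp.~619--644.

\bibitem{KV} {\sc C.~Kipnis and S.~R.~S. Varadhan}, {\em Central limit theorem for
additive functionals of reversible Markov processes and applications to simple
exclusions}, Comm. Math. Phys., 104 (1986), pp.~1--19.

\bibitem{KN} {\sc O.~Klein and Y.~Nishina}, {\em \"Uber die Streuung von Strahlung
durch freie Elektronen nach der neuen relativistischen Quantendynamik von Dirac},
Z. Phys., 52 (1929), pp.~853--868.

\bibitem{LP} {\sc P.~D. Lax and R.~S. Phillips}, {\em Scattering Theory}, Academic
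Press, 1967.

\bibitem{LS} {\sc J.~Lukkarinen and H.~Spohn}, {\em Kinetic limit for wave
propagation in a random medium}, Arch. Ration. Mech. Anal., 183 (2007),
pp.~93--162.

\bibitem{NP} {\sc D.~I. Nagirner and J.~Poutanen}, {\em Relativistic kinetic
equation for induced Compton scattering of polarized radiation}, Astron.
Astrophys., 379 (2001), pp.~664--682.

\bibitem{Pauli} {\sc W.~Pauli}, {\em \"Uber das thermische Gleichgewicht zwischen
Strahlung und freien Elektronen}, Z. Phys., 18 (1923), pp.~272--286.

\bibitem{PS} {\sc M.~E. Peskin and D.~V. Schroeder}, {\em An Introduction to
Quantum Field Theory}, Westview Press, 1995.

\bibitem{PV} {\sc F.~Poupaud and A.~Vasseur}, {\em Classical and quantum transport
in random media}, J. Math. Pures Appl., 82 (2003), pp.~711--748.

\bibitem{RPK} {\sc L.~Ryzhik, G.~Papanicolaou, and J.~B. Keller}, {\em Transport
equations for elastic and other waves in random media}, Wave Motion, 24 (1996),
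pp.~327--370.

\bibitem{Spohn} {\sc H.~Spohn}, {\em Derivation of the transport equation for
electrons moving through random impurities}, J. Stat. Phys., 17 (1977),
pp.~385--412.

\end{thebibliography}
\end{document}
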